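# Character sheaves and sharp bounds for character values

Claude

*Autonomous unpublished manuscript*

## Introduction

**0.1.** Let $\mathbf k$ be an algebraic closure of $\mathbf F_q$, of characteristic $p$. Let $G$ be a simply connected almost simple group over $\mathbf k$ with an $\mathbf F_q$-structure, and let $\Gamma=G(\mathbf F_q)$. Character sheaves were invented to give access to the values $\chi(g)$ of the irreducible characters of $\Gamma$. In [L5], Lusztig showed that their partition into two-sided cells is compatible with convolution, and he described each cell as a categorical centre. Here we use the cells to find how large $\chi(g)$ can be.

For the symmetric groups, sharp bounds of the form $|\chi(g)|\le\chi(1)^\alpha$ were found by Larsen and Shalev [LaS]. For $\Gamma$, the strongest earlier results that we know are the following. Bezrukavnikov, Liebeck, Shalev and Tiep [BLST] and Taylor and Tiep [TT] obtained explicit, often sharp exponents, up to a factor depending on the rank. They assume that $p$ is good and that the centralizer of $g$ lies in a proper Levi subgroup, which excludes unipotent elements. To state the other results, put
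$$z=z(g)=\log|Z_\Gamma(g)|/\log|\Gamma|.$$
Guralnick, Larsen and Tiep [GLT] proved that for classical groups one can take $\alpha\to0$ as $z\to0$. Larsen and Tiep [LT] proved that one can always take $\alpha=1-c(1-z)$, with a very small absolute constant $c>0$.

We show that, in large rank and good characteristic, the true exponent is $\sqrt z$.

**0.2.** The basic result holds for all $G,p,q,\chi,g$. The two-sided cell of $\chi$ determines a closed nilpotent cone $\Lambda_\chi\subset\mathfrak g^*$. We prove (Theorem 6.1) that
$$|\chi(g)|\le M\,q^{\frac12\dim\Lambda_\chi^g},\tag{a}$$
where $\Lambda_\chi^g$ is the fixed point set of $g$ and $M$ depends only on the rank. This is the estimate suggested by the orbit method. When $p$ is good and the connected centralizer of $g$ lies in a Levi subgroup, it gives back the exponent of [BLST], [TT].

We then estimate $\dim\Lambda_\chi^g$. For $p$ good, for all types and all $g$, we obtain (Theorem 6.2)
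$$|\chi(g)|\le M\,\chi(1)^{\frac12\left(1+\dim Z(g)/\dim G\right)}.\tag{b}$$

Finally, let $\varepsilon>0$. For $p$ good and rank sufficiently large in terms of $\varepsilon$ alone, we prove (Theorem 6.3)
$$|\chi(g)|\le\chi(1)^{\sqrt z+\varepsilon(1-\sqrt z)}.\tag{c}$$
There is no constant factor and no condition on $q$, $\chi$ or $g$. The exponent $\sqrt z$ is best possible for every $z\in[0,1]$, so (c) gives the optimal form of the theorems of both [GLT] and [LT].

For symplectic and orthogonal groups with $p=2$ we prove (c) only with $(1+z)/2$ in place of $\sqrt z$; the two agree to first order at $z=1$. We do not prove (b) for bad $p$, and we do not treat the Suzuki and Ree groups.

As an application, the random walk generated by any noncentral class of size $|\Gamma|^{o(1)}$ in a classical group has a cutoff (Corollary 6.7). This extends Hildebrand's theorem on transvections [Hi]. It is the analogue of a theorem of Berestycki and Şengül on symmetric groups [BS].

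**0.3. Notation.** Fix a Borel subgroup $B$ and a maximal torus $T\subset B$, with Weyl group $W$. Let $r=\dim T$, $\nu=\dim G/B$, $\Delta=\dim G$, $\mathfrak g=\operatorname{Lie}G$. The centralizer of $g$ in $G$ is $Z(g)$. A subscript $\mathbf C$ refers to the complex group of the same type. Let $e_\alpha,h_\alpha$ be a Chevalley basis, and let $f_\alpha\in\mathfrak g^*$ be the vector of weight $\alpha$ in the dual basis. We identify $T^*G$ with $G\times\mathfrak g^*$ by right translations. Sheaves have coefficients in $\bar{\mathbf Q}_l\cong\mathbf C$.

The letter $c$ denotes a positive absolute constant, and $M$ denotes a number of the form $(r+1)^{cr}$. Both may change from line to line. Constants implied by $O(\ )$ are absolute.

The results that we quote from [L3] and [Sh] were proved under a restriction on $p$ for exceptional groups. It was needed for cleanness, which is now known in general [L4]. This matters only for (a) for exceptional groups in bad characteristic.

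**0.4.** In Section 1 we bound the singular support of a character sheaf in terms of its cell, and deduce a vanishing theorem for its stalks. Nilpotency of the singular support is due to Mirković and Vilonen [MV] and Ginzburg in characteristic $0$, and to Psaromiligkos [Ps] in characteristic $p$. The idea of bounding a trace function through the fibres of the characteristic cycle appears in Sawin's work on automorphic forms [Sa]. Section 2 passes from sheaves to characters, using the convolution theorem of [L5].

Section 3 contains an inequality for arbitrary linear sections of a nilpotent orbit. Its proof adapts Berndtsson's complex form of Prékopa's theorem [Bn]; compare the use of balanced metrics in [RTZ]. Section 4 gives a finer inequality for classical groups. Sections 5 and 6 remove the factor $M$. There we borrow two devices: products of random conjugates from [LT], and tensor powers from [GLT].

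## Contents

1. The singular support of a character sheaf.
2. Cells and irreducible characters.
3. Linear sections of nilpotent orbits.
4. Fixed points for classical groups.
5. Products of conjugates.
6. The main results.

## 1. The singular support of a character sheaf

**1.1.** A constructible complex $K$ on a smooth variety $X$ has a singular support $SS(K)$, a closed cone in $T^*X$, and a characteristic cycle $CC(K)$. See [Be], [S1], and [UYZ], [Ba] for $l$-adic coefficients. We use the following properties.

(a) $SS$ commutes with smooth inverse image. For $\pi:X\to Y$ proper, $SS(\pi_*K)$ lies in the set $\pi_\circ SS(K)$ of covectors whose inverse image at some point of $X$ is in $SS(K)$. A direct summand of $K$ has singular support contained in $SS(K)$.

(b) Let $i:Y\to X$ be a smooth closed subvariety of codimension $d$ whose conormal bundle meets $SS(K)$ only in the zero section. Then $i^!K\cong i^*K[-2d]$.

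(c) $CC$ is additive and commutes, up to sign, with smooth inverse image. If $K$ is perverse, the support of $CC(K)$ is $SS(K)$.

**1.2.** We show:

(a) *Let $K$ be perverse, let $x\in X$ and let $e=\dim(SS(K)\cap T_x^*X)$. Then $\mathcal H^j_xK=0$ for $j>e-\dim X$.*

We may assume that $x$ is in the support of $K$. Put $d=\dim X-e$. Some $d$-dimensional subspace of $T_x^*X$ meets $SS(K)$ only in $0$. It is the conormal space at $x$ of a smooth subvariety $Y$. After shrinking $X$, we may assume that $Y$ is defined by $d$ equations and that 1.1(b) applies.

Since $Y$ is defined by $d$ equations, $i^!K$ lies in perverse degrees $\le d$. Hence $i^*K=i^!K[2d]$ lies in perverse degrees $\le-d$, and its stalks vanish in degrees $>-d$.

**1.3.** We recall the facts needed from [L5]. Fix $n$ prime to $p$, and consider pairs $w\cdot\lambda$, where $w\in W$ and $\lambda$ is a character of the $n$-torsion of $T$. To $\lambda$ is attached a reflection subgroup $W_\lambda$ of $W$. Write $w=w_1w'$, with $w'\in W_\lambda$ and $w_1$ of minimal length in $wW_\lambda$.

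The pairs carry a preorder $\preceq$, whose equivalence classes are the two-sided cells. If $w\cdot\lambda$ lies in the cell $\mathbf c$, then $a(\mathbf c)$ is the value at $w'$ of the $a$-function of $W_\lambda$. If $\mathbf c'\preceq\mathbf c$, then $a(\mathbf c')\ge a(\mathbf c)$. See [L5, 1.9, 1.11].

The character $\lambda$ defines a rank one local system $L_{w,\lambda}$ on $BwB$, which we extend by zero to $G$. Let $P_{w,\lambda}$ be the corresponding simple perverse sheaf on $G$. In the Grothendieck group,
$$[P_{w,\lambda}]=\sum_y n_y[L_{y,\lambda}],\tag{a}$$
where the nonzero $n_y$ are, up to sign, values at $1$ of Kazhdan–Lusztig polynomials of $W_\lambda$. See [L5, 2.12], [L1, 1.24]. The same integers occur over $\mathbf C$.

Let $\mu:G\times G\to G$ be $(x,g)\mapsto x^{-1}gx$. If $w(\lambda)=\lambda$, then $\mu^*P_{w,\lambda}$ descends to $G/B\times G$. Its direct image on $G$ is, up to shift, the semisimple complex $R^w_\lambda$ of [L5, 5.1]. The character sheaves are the simple summands of these complexes, up to shift and for varying $n$. We take $n$ so divisible that all Frobenius-stable character sheaves occur. Each character sheaf $A$ has a cell $\mathbf c_A$, with the following properties.

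(b) A shift of $A$ is a summand of $R^w_\lambda$ for some $w\cdot\lambda\in\mathbf c_A$. Whenever a shift of $A$ is a summand of $R^w_\lambda$, we have $\mathbf c_A\preceq w\cdot\lambda$. See [L5, 5.1(b)].

(c) If $A,A'$ are character sheaves, every composition factor $A''$ of the perverse cohomology of the convolution $A*A'$ is a character sheaf with $\mathbf c_{A''}\preceq\mathbf c_A$. See [L5, 5.19(a)].

**1.4.** Let $w\cdot\lambda\in\mathbf c$. Over $\mathbf C$, localization identifies $P_{w,\lambda}$ with a simple highest weight module whose integral Weyl group is $W_\lambda$. The projection of its singular support to $\mathfrak g^*_{\mathbf C}$ is the associated variety of this module [BB]. By [BV] and [Jo], the $G_{\mathbf C}$-saturation of that variety is the closure of a nilpotent orbit $\mathcal O_{\mathbf c}$, which depends only on $\mathbf c$ and satisfies
$$\dim\mathcal O_{\mathbf c}=2(\nu-a(\mathbf c)).$$

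Let $\mathfrak m$ be the span of the $f_\alpha$ such that $\alpha$ has weight $\ge2$ for the weighted Dynkin diagram of $\mathcal O_{\mathbf c}$. It is $B$-stable and defined over $\mathbf Z$, and $\bar{\mathcal O}_{\mathbf c}=G_{\mathbf C}\mathfrak m_{\mathbf C}$. Over $\mathbf k$ we define
$$\Lambda_{\mathbf c}=G\,\mathfrak m\subset\mathfrak g^*.$$
This is a closed $G$-stable cone. By semicontinuity of the fibre dimension of $G\times\mathfrak m\to\mathfrak g^*$, its dimension is at most $2(\nu-a(\mathbf c))$.

**1.5.** We show:

(a) *If $w\cdot\lambda\in\mathbf c$, then $SS(P_{w,\lambda})\subset G\times\Lambda_{\mathbf c}$.*

The local system $L_{y,\lambda}$ is trivialized by a Galois covering of degree prime to $p$. So $L_{y,\lambda}$ and $L_{y,1}$ have the same wild ramification, and hence the same characteristic cycle [SY]. Let $\zeta_y$ be the characteristic cycle of the constant sheaf on $ByB/B$, extended by zero to $G/B$. By 1.3(a), $CC(P_{w,\lambda})$ is, up to sign, the inverse image of $\zeta=\sum n_y\zeta_y$. The same holds over $\mathbf C$.

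We claim that $\zeta_y$ is the specialization of $\zeta_{y,\mathbf C}$. Let $\pi:Y\to G/B$ be a Bott–Samelson resolution over $\mathbf Z_{(p)}$. In $Y$ the Schubert cell is the complement of a relative normal crossing divisor. In either characteristic, the extension by zero of the constant sheaf to $Y$ has as characteristic cycle $(-1)^{\dim Y}$ times the sum of the conormal bundles of the closed strata [S1].

These strata are $B$-stable. Hence $\pi_\circ$ carries their conormal bundles into the union of the conormal bundles of the Schubert cells, which has dimension $\dim G/B$. Under this dimension condition, $CC$ commutes with direct image by a morphism of smooth projective varieties [S2]. The direct image of a cycle is a Gysin map followed by a proper push-forward, and both commute with specialization [Fu, 20.3]. The claim follows.

Thus the support of $\zeta$ lies in the closure, over $\mathbf Z_{(p)}$, of the support of $\zeta_{\mathbf C}$. Over $\mathbf Z_{(p)}$, the proper morphism $G\times^B\mathfrak m\to\mathfrak g^*$ has closed image, with geometric fibres $\bar{\mathcal O}_{\mathbf c}$ and $\Lambda_{\mathbf c}$. The inverse image of this closed set under the moment map contains the support of $\zeta_{\mathbf C}$, hence that of $\zeta$. Now (a) follows from 1.1(c).

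**1.6.** Let $A$ be a character sheaf with cell $\mathbf c$, and let $g\in G$. We show:

(a) *$SS(A)\cap T^*_gG\subset\Lambda_{\mathbf c}^g$. Consequently $\mathcal H^j_gA=0$ for $j>\dim\Lambda_{\mathbf c}^g-\Delta$.*

Choose $w\cdot\lambda\in\mathbf c$ as in 1.3(b). The inverse image under $\mu$ of a covector $\xi$, at the point $(x,g)$, has second component $\mathrm{Ad}^*(x)\xi$. Since $\Lambda_{\mathbf c}$ is $G$-stable, 1.5(a) and 1.1(a) give
$$SS(A)\subset SS(R^w_\lambda)\subset G\times\Lambda_{\mathbf c}.$$

By equivariance, $\mu^*A\cong\mathrm{pr}_2^*A$. So for $(g,\xi)\in SS(A)$, the first component of the inverse image of $\xi$ at $(1,g)$ is zero. This says that $\xi$ vanishes on $(\mathrm{Ad}(g)-1)\mathfrak g$, that is, $g$ fixes $\xi$. The second assertion follows from 1.2(a).

## 2. Cells and irreducible characters

**2.1.** We show:

(a) *For any character sheaf $A$ and any $g\in G$, we have $\sum_j\dim\mathcal H^j_gA\le M$.*

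We have $|W|\le M$. Also, in a connected reductive group of rank $\le r$, the component group of the centralizer of an element has order at most $c^r$.

By [L3, 4.4, 23.1], $A$ is a summand of a complex $K$ induced from an irreducible cuspidal local system on a Levi subgroup. The rank of this local system is at most $c^r$. Let $g=su$ be the Jordan decomposition, and put $H=Z(s)^0$. By the proof of [L3, 8.5], $K_g$ is a sum of at most $|W|$ stalks at $u$ of complexes on $H$, induced from cuspidal local systems of rank at most $c^r$.

On the unipotent variety of $H$, each of these complexes is a sum of at most $M$ shifted complexes $IC_\iota$, by [L2, 6.5]. Here $\iota$ denotes a unipotent class with an irreducible equivariant local system. So it suffices to bound the stalks of $IC_\iota$.

By [L3, 24.4, 24.8], these stalks lie in degrees of one parity. The multiplicities of a pair $\iota'$ in them are the coefficients of a polynomial $P_{\iota',\iota}\in\mathbf N[Q]$ of degree at most $\Delta$, with $P_{\iota,\iota}=1$. For all sufficiently divisible powers $Q$ of $p$,
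$$\sum_{\iota_1,\iota_2}P_{\iota_1,\iota'}\,P_{\iota_2,\iota}\,\lambda_{\iota_1,\iota_2}=\omega_{\iota',\iota}.\tag{b}$$
We normalize $\lambda$ and $\omega$ by dividing by $|H(\mathbf F_Q)|$, and expand them in $Q^{-1}$.

The term $\lambda_{\iota_1,\iota_2}$ is zero unless $\iota_1,\iota_2$ are given by representations $\phi_1,\phi_2$ of the component group of the same centralizer $Z$. In that case the order formula for the rational forms of $Z^0$ gives
$$\lambda_{\iota_1,\iota_2}=Q^{-\dim Z}\sum_{j\ge0}Q^{-j}\dim\operatorname{Hom}_{Z/Z^0}(\phi_1,\phi_2\otimes H^{2j}(BZ^0)).$$
The term $\omega_{\iota',\iota}$ is zero unless $\iota',\iota$ correspond to representations $E',E$ of the same relative Weyl group $\mathcal W$. In that case it is a Molien series
$$\omega_{\iota',\iota}=Q^{-b}\sum_{j\ge0}Q^{-j}\dim\operatorname{Hom}_{\mathcal W}(E',E\otimes S^jX),$$
where $b\ge0$ and $X$ is a representation of $\mathcal W$ of dimension at most $r$.

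All these coefficients are nonnegative. Keeping only the term $\iota_1=\iota_2=\iota'$ in (b), we see that each coefficient of $P_{\iota',\iota}$ is at most
$$|W|\max_{j\le\Delta}\dim S^jX\le|W|(\Delta+1)^r\le M.$$
Summing over the degrees and over the local systems on the class of $u$, we get (a).

**2.2.** Let $A$ be a Frobenius-stable character sheaf. Give it a Weil structure which is pure of weight $\Delta$, and let $\chi_A:\Gamma\to\mathbf C$ be its characteristic function. The $\chi_A$ form an orthonormal basis of the class functions [L3, §25]. The eigenvalues of Frobenius on $\mathcal H^j_gA$ have absolute value at most $q^{(\Delta+j)/2}$. Hence 1.6(a) and 2.1(a) give
$$|\chi_A(g)|\le M\,q^{\frac12\dim\Lambda^g_{\mathbf c_A}}.\tag{a}$$

**2.3.** Let $\mathcal V_{\mathbf c}$ be the span of the $\chi_A$ with $\mathbf c_A=\mathbf c$. By the classification [L3, 23.1], $\dim\mathcal V_{\mathbf c}\le c^r$. We show:

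(a) *Every irreducible character $\chi$ of $\Gamma$ lies in $\mathcal V_{\mathbf c}$ for a unique cell $\mathbf c=\mathbf c_\chi$.*

Convolution of complexes induces convolution of characteristic functions. By 1.3(c), the spaces $\bigoplus_{\mathbf c'\preceq\mathbf c}\mathcal V_{\mathbf c'}$ and $\bigoplus_{\mathbf c'\prec\mathbf c}\mathcal V_{\mathbf c'}$ are therefore ideals in the convolution algebra of class functions. Any such ideal is spanned by irreducible characters. Hence so is $\mathcal V_{\mathbf c}$, which is the orthogonal complement of the second ideal in the first.

We put $\Lambda_\chi=\Lambda_{\mathbf c_\chi}$.

**2.4.** We show:

(a) *$q^{\nu-a(\mathbf c_\chi)}\le M\chi(1)$.*

Embed $G$, over $\mathbf F_q$, as the derived group of a reductive group $\tilde G$ with connected centre. Let $\tilde\chi$ be an irreducible character of $\tilde G(\mathbf F_q)$ whose restriction contains $\chi$. By Clifford theory, $\tilde\chi(1)\le(r+1)\chi(1)$.

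By Shoji's theorem [Sh], the family of $\tilde\chi$ has the same span as the characteristic functions of the character sheaves in the corresponding cell $\tilde{\mathbf c}$ of $\tilde G$. Put $a=a(\tilde{\mathbf c})$. By [L1, 4.26] and [GM, §2.3], $\tilde\chi(1)$ is the value at $q$ of a polynomial of degree $\nu-a$. (The normalization of $a$ is that of [L5, 6.2, 6.8].) This polynomial is a monic divisor of the order polynomial of $G$, divided by an integer which is at most $M$. It has $O(r\log(r+1))$ cyclotomic factors, and $\Phi_d(q)\ge\frac14q^{\deg\Phi_d}$. Hence $q^{\nu-a}\le M\tilde\chi(1)$.

A complex $R^w_{\tilde\lambda}$ on $\tilde G$ restricts, up to shift, to $R^w_\lambda$, where $\lambda$ is the restriction of $\tilde\lambda$ and $W_\lambda=W_{\tilde\lambda}$. So by 1.3(b), $\tilde\chi|_\Gamma$ lies in the sum of the $\mathcal V_{\mathbf c}$ with $a(\mathbf c)\ge a$. It is not orthogonal to $\chi$. Therefore $a(\mathbf c_\chi)\ge a$, and (a) follows.

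## 3. Linear sections of nilpotent orbits

**Proposition 3.1.** *Let $\mathcal O\subset\mathfrak g^*_{\mathbf C}$ be a nilpotent orbit of dimension $2m$, and let $S\subset\mathfrak g_{\mathbf C}^*$ be any linear subspace. Then*
$$\dim(\bar{\mathcal O}\cap S)\le m\,(1+\dim S/\Delta).$$

Since $\bar{\mathcal O}$ is a finite union of orbits of dimension at most $2m$, it is enough to treat $\mathcal O\cap S$. We may assume that $m>0$ and that $\mathcal O\cap S$ is nonempty. Let $d$ be its codimension in $\mathcal O$, and put $\theta=1-\dim S/\Delta$. We must show that $d\ge m\theta$.

Let $\Omega$ be the $m$-th power of the symplectic form of $\mathcal O$, and let $\beta$ be the measure $|\Omega|^2$. It is finite on bounded sets [Ra], and dilation by $s\in\mathbf C^*$ multiplies it by $|s|^{2m}$. Choose a hermitian norm on $\mathfrak g^*_{\mathbf C}$ invariant under a maximal compact subgroup. Write $y=y'+y''$, with $y'\in S$ and $y''\perp S$. For $t\in\mathbf R$ put
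$$\varphi_t(y)=|y'|^2+e^t|y''|^2,\qquad F(t)=-\log\int_{\mathcal O}e^{-\varphi_t}\,d\beta.$$
Let $\mathbf E_t$ be the expectation for the probability measure proportional to $e^{-\varphi_t}\beta$, and put $f=e^t|y''|^2$. Then
$$F'(t)=\mathbf E_tf,\qquad F''(t)=\mathbf E_tf-\mathbf E_t(f-\mathbf E_tf)^2.$$
The proposition follows, by letting $t\to\infty$, from the next three statements.

(a) *$F'(0)=m\theta$.*

By homogeneity, $\int e^{-s|y|^2}d\beta$ is proportional to $s^{-m}$, so $\mathbf E_0|y|^2=m$. The covariance form of $y$ is invariant under the compact group, which acts irreducibly on $\mathfrak g^*_{\mathbf C}$. By Schur's lemma it is scalar. Hence $\mathbf E_0|y''|^2=m\theta$.

(b) *$F(t)-dt$ is bounded above for $t\ge0$.*

Take a small open piece of the smooth locus of a component of $\mathcal O\cap S$ of codimension $d$. The tube of radius $e^{-t/2}$ around it has measure at least a constant times $e^{-dt}$. On this tube $\varphi_t$ is bounded independently of $t$.

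(c) *$F$ is convex.*

First, a holomorphic function on $\mathcal O$ invariant under the unit circle is constant. Indeed, it is invariant under $\mathbf C^*$. It extends to the normalization of $\bar{\mathcal O}$, since the boundary has codimension at least $2$. There $\mathbf C^*$ contracts every point into the finite fibre over $0$. So the function takes finitely many values, and $\mathcal O$ is connected.

The function $u=f-\mathbf E_tf$ is invariant under the circle and has mean zero. Averaging over the circle, we see that $u\Omega$ is orthogonal to every holomorphic top form that is square integrable for the weight $e^{-\varphi_t}$. Thus $u\Omega$ is the solution of least norm of the equation $\bar\partial U=\bar\partial f\wedge\Omega$.

The manifold $\mathcal O$ is quasi-projective, so it admits a complete Kähler metric. The function $\varphi_t$ is strictly plurisubharmonic. The $L^2$ estimate for forms of type $(2m,1)$, in the version of [De, Théorèmes 1.5, 4.1], therefore gives
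$$\mathbf E_tu^2\le\mathbf E_t|\bar\partial f|^2,$$
where the norm is taken in the metric $i\partial\bar\partial\varphi_t$ on $\mathcal O$. In the ambient space, with coordinates $(y',e^{t/2}y'')$, this metric is the standard one and $|\bar\partial f|^2=f$. Restriction to $\mathcal O$ can only decrease the norm of a covector. So $\mathbf E_tu^2\le\mathbf E_tf$, which is (c).

**3.2.** In the rest of this section and in Section 4, we fix a cell $\mathbf c$ and write $\Lambda=\Lambda_{\mathbf c}$, $m=\nu-a(\mathbf c)$.

Among the subspaces $S$ of a given dimension, those with $\dim(\Lambda\cap S)\ge e$ form a closed $B$-stable subset of a Grassmannian. By Borel's fixed point theorem, we can therefore replace $S$ by a $B$-stable subspace of the same dimension without decreasing $\dim(\Lambda\cap S)$. The same applies to any closed $G$-stable cone in place of $\Lambda$. Closed $B$-invariant conditions on $S$, such as being a subalgebra, can be preserved.

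For $B$-stable $S$, let $\Psi(S)$ be the set of roots $\alpha$ with $f_\alpha\in S$. We show:

(a) *If $S\subset\mathfrak g^*$ and $S_{\mathbf C}\subset\mathfrak g^*_{\mathbf C}$ are $B$-stable and $\Psi(S)=\Psi(S_{\mathbf C})$, then $\dim(\Lambda\cap S)\le m(1+\dim S_{\mathbf C}/\Delta)$.*

By the Bruhat decomposition, $\Lambda\cap S=\bigcup_wB\,(w\mathfrak m\cap S)$, and similarly over $\mathbf C$. The space $w\mathfrak m\cap S$ is spanned by the same $f_\alpha$ in both characteristics. So $B\,(w\mathfrak m\cap S)$ is the image of a morphism over $\mathbf Z$ whose source is smooth with irreducible fibres. By semicontinuity of fibre dimension, its dimension over $\mathbf k$ is at most its dimension over $\mathbf C$. Now apply 3.1.

**3.3.** Assume that $p$ is good. In type $A$ we replace $G$ by $GL_{r+1}$. This does not change $\dim\Lambda^g$, because the map $\mathfrak{gl}_{r+1}^*\to\mathfrak{sl}_{r+1}^*$ is equivariant and is injective on nilpotent elements. We keep the old meaning of $\Delta$ and $Z(g)$. We can now identify $\mathfrak g^*$ with $\mathfrak g$, and centralizers are smooth.

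Let $S\subset\mathfrak g$ be $B$-stable. Put $\Psi=\Psi(S)$, and let $J$ be the set of simple roots $\alpha$ with $-\alpha\in\Psi$. Since $p$ is good, Chevalley's formulas for the action of root subgroups give the following.

(a) If $\alpha\in\Psi$, $\beta>0$ and $\alpha+\beta$ is a root, then $\alpha+\beta\in\Psi$. In particular, the negative roots in $\Psi$ lie in the span of $J$.

(b) If $\alpha\in J$, then $h_\alpha\in S$, and $\Psi$ contains every positive root not orthogonal to $\alpha$.

We show:

(c) *For $p$ good and $g\in G$, we have $\dim\Lambda^g\le m\,(1+\dim Z(g)/\Delta)$.*

Replace $\mathfrak g^g$ by a $B$-stable subspace $S$, as in 3.2. By (a) and (b), the complex span $S_{\mathbf C}$ of the $e_\alpha$ $(\alpha\in\Psi)$ and the $h_\alpha$ $(\alpha\in J)$ is $B_{\mathbf C}$-stable. Outside type $A$, we have $\dim S_{\mathbf C}\le\dim S=\dim Z(g)$.

In type $A$ we have $\dim S=\dim Z(g)+1$, and we may take $S$ to be an associative algebra containing $1$. It then contains a diagonal matrix outside the span of the $h_\alpha$, $\alpha\in J$. Indeed, take $1$ if $J$ is empty, and $e_\alpha e_{-\alpha}$ with $\alpha\in J$ otherwise. So again $\dim S_{\mathbf C}\le\dim Z(g)$, and (c) follows from 3.2(a).

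**3.4.** We show:

(a) *If $p=2$ and $G$ has type $B_r$ or $D_r$, then $\dim\Lambda^g\le m\,(1+\dim Z(g)/\Delta)+O(r)$.*

Let $V$ be the natural module of dimension $2r$, and let $e$ be the dimension of the commutant of $g$ in $\operatorname{End}V$. By [He], $\dim Z(g)\ge e/2-O(r)$. Decomposing $V$ into Jordan blocks shows that $\dim(\bigwedge^2V)^g\le e/2+2r$. The modules $\mathfrak g^*$ and $\bigwedge^2V$ share a composition factor of codimension $O(r)$ in each. Hence $\dim(\mathfrak g^*)^g\le\dim Z(g)+O(r)$.

Replace $(\mathfrak g^*)^g$ by a $B$-stable subspace $S$. Let $S_{\mathbf C}$ be the $B_{\mathbf C}$-module generated by the $f_\alpha$ for the long roots $\alpha\in\Psi(S)$. These are extremal weight vectors. By [BGG, 2.9], any extremal weight of $S_{\mathbf C}$ lies below one of these $\alpha$ in the Bruhat order. Over $\mathbf k$, the corresponding line lies in the closure of the $B$-orbit of $\mathbf kf_\alpha$, hence in $S$. Thus $\Psi(S)$ and $\Psi(S_{\mathbf C})$ have the same long roots.

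There are at most $2r$ short roots. So $\dim S_{\mathbf C}\le\dim S+3r$. Also, if $S'$ is the reduction of $S_{\mathbf C}$ modulo $2$, then $S\cap S'$ has codimension at most $3r$ in $S$. As $\Lambda$ is a cone, $\dim(\Lambda\cap S)\le\dim(\Lambda\cap S')+3r$. Now apply 3.2(a) to $S'$.

## 4. Fixed points for classical groups

**4.1.** In this section $p$ is good and $H$ is $GL(V)$, $Sp(V)$ or $SO(V)$, with Lie algebra $\mathfrak h$. Put $N=\dim V$. Let $\kappa=1$ in the first case and $\kappa=1/2$ in the others.

For $x\in\operatorname{End}V$, let $\|x\|^2$ be the dimension of the commutant of $x$. Thus $\|x\|$ is the Euclidean norm of the vector of column lengths of the Jordan types of $x$, taken over all eigenvalues. For $x$ in $H$ or in $\mathfrak h$ we have
$$\dim Z_H(x)=\kappa\|x\|^2+O(N).$$
We show:

(a) *If $t$ is semisimple, $y$ is nilpotent and $ty=yt$, then $\|t+y\|\ge\|t\|+\|y\|-N$.*

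Let $a_{ij}$ be the length of the $i$-th column of $y$ on the $j$-th eigenspace of $t$. Let $n_i$ and $b_j$ be the row and column sums of $(a_{ij})$. The numbers $u_i=n_i/\|y\|$ and $v_j=b_j/\|t\|$ lie in $[0,1]$ and form unit vectors. Hence
$$\|t+y\|\ge\sum a_{ij}u_iv_j\ge\sum a_{ij}(u_i+v_j-1)=\|y\|+\|t\|-N.$$

**4.2.** Let $x\in\mathfrak h$ be nilpotent, with orbit $\mathcal O'$, and put $\sigma=1-\|x\|/N$. We show:

(a) *For any Lie subalgebra $S$ of $\mathfrak h$,*
$$\dim\mathcal O'-\dim(\bar{\mathcal O}'\cap S)\ge\sigma\operatorname{codim}S-O(N^{3/2}).$$

Put $v=\dim S/(\kappa N^2)$. Up to $O(N)$,
$$\dim\mathcal O'=\kappa N^2(2\sigma-\sigma^2),\qquad\operatorname{codim}S=\kappa N^2(1-v).$$
If $v\le\sigma$, then (a) follows from $\dim(\bar{\mathcal O}'\cap S)\le\dim S$, because
$$2\sigma-\sigma^2-v-\sigma(1-v)=(1-\sigma)(\sigma-v)\ge0.$$

Assume that $v>\sigma$. By 3.2 we may assume that $S$ is stable under a Borel subgroup. Let $J$ be as in 3.3, and let $\mathfrak p=\mathfrak l\oplus\mathfrak u$ be the corresponding parabolic subalgebra. Then $S\subset\mathfrak p$ by 3.3(a). By 3.3(b), $S$ contains the root spaces of the positive roots not orthogonal to $J$. Being a subalgebra, it also contains all root spaces of $\mathfrak l$.

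Write $\mathfrak l$ as the centralizer of a semisimple element $t\in\mathfrak h$. Consider the eigenspaces of $t$ of dimension at least $2$. Let $b$ be the sum of their dimensions, and $b_0^2$ the sum of the squares of their dimensions. Then $b_0\le b\le N$ and $\|t\|\le b_0+\sqrt N$.

Up to $O(N)$, the algebra $\mathfrak l$ has $\kappa b_0^2$ roots, and there are $\kappa(N^2-(N-b)^2-b_0^2)$ other roots not orthogonal to $J$. Half of the latter are positive. Hence
$$\dim S\ge\kappa\,(Nb-b^2/2+b_0^2/2)-O(N)\ge\kappa Nb_0-O(N),$$
and so
$$\|t\|/N\le v+O(N^{-1/2}).\tag{b}$$

The projection to $\mathfrak l$ of an element of $\bar{\mathcal O}'\cap\mathfrak p$ is a limit of conjugates of that element, so it lies in $\bar{\mathcal O}'$. For nilpotent orbits $\mathcal O''$ of $\mathfrak h$ and $\mathcal O_L$ of $\mathfrak l$, we have
$$\dim\big(\mathcal O''\cap(\mathcal O_L+\mathfrak u)\big)\le\tfrac12(\dim\mathcal O''+\dim\mathcal O_L).$$
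This is [L2, 1.2], transported by $y\mapsto1+y$ or by the Cayley transform. Thus, for some orbit $\mathcal O_L\subset\bar{\mathcal O}'\cap\mathfrak l$,
$$\dim(\bar{\mathcal O}'\cap S)\le\tfrac12(\dim\mathcal O'+\dim\mathcal O_L).\tag{c}$$

Let $y\in\mathcal O_L$. Then $\|y\|\ge\|x\|$, so 4.1(a) gives $\|t+y\|\ge\|t\|-\sigma N$. Put $\phi(w)=w^2-\max(w-\sigma,0)^2$ for $w\ge0$. This function is nondecreasing, with slope at most $2$. Using (b), we get
$$\begin{aligned}\dim\mathcal O_L&=\kappa(\|t\|^2-\|t+y\|^2)+O(N)\\&\le\kappa N^2\phi(\|t\|/N)+O(N)\le\kappa N^2(2v\sigma-\sigma^2)+O(N^{3/2}).\end{aligned}$$
Substituting this in (c) gives (a).

**4.3.** We show:

(a) *For $g\in H$ and any nilpotent orbit $\mathcal O\subset\mathfrak h$, we have $\dim\mathcal O^g\le(\|g\|/N)\dim\mathcal O+O(N^{3/2})$.*

We may assume that $\mathcal O^g$ is nonempty. Suppose first that $g$ is unipotent. Let $x\in\mathfrak h$ be $g-1$ or the Cayley transform of $g$, with orbit $\mathcal O'$. Let $S$ be the centralizer in $\mathfrak h$ of a point of $\mathcal O$, so that $\operatorname{codim}S=\dim\mathcal O$. Computing in two ways the dimension of the variety of commuting pairs in $\mathcal O\times\mathcal O'$, we find
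$$\dim\mathcal O-\dim\mathcal O^g=\dim\mathcal O'-\dim(\mathcal O'\cap S).$$
So (a) follows from 4.2(a).

In general let $g=su$, and let $V_i$ be the eigenspaces of $s$, of dimensions $N_i$. The group $Z_H(s)^0$ is a product of classical groups. When $\kappa=1/2$, a general linear factor corresponds to two dual eigenspaces. The set $\mathcal O^s$ is a finite union of $Z_H(s)^0$-orbits. Let $\xi=\bigoplus\xi_i$ lie in one of them, and write $u=\bigoplus u_i$. By the unipotent case, the fixed points of $u$ on this orbit have dimension at most
$$\kappa\sum_i\frac{\|u_i\|}{N_i}\big(N_i^2-\|\xi_i\|^2\big)+O(N^{3/2}).$$
We have $\|u_i\|\le\|g\|$. The vector of column lengths of $\xi$ is the sum of those of the $\xi_i$, so
$$\|\xi\|^2\le\Big(\sum\|\xi_i\|\Big)^2\le N\sum\|\xi_i\|^2/N_i.$$
Hence the dimension is at most $\kappa\|g\|(N-\|\xi\|^2/N)+O(N^{3/2})$, which gives (a).

Since $\Lambda$ is a finite union of nilpotent orbits of dimension at most $2m$, we deduce:

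(b) *For $G$ of classical type, $p$ good and $g\in G$,*
$$\dim\Lambda^g\le2m\sqrt{\dim Z(g)/\Delta}+O(r^{3/2}).$$

## 5. Products of conjugates

**5.1.** In this section $G$ is classical of large rank. Let $V$ be the natural module of $\Gamma$, of dimension $N$ over $\mathbf F_Q$. Here $Q=q^2$ in the unitary case and $Q=q$ otherwise. For $p=2$ the groups $\Gamma$ of types $B_r$ and $C_r$ are isomorphic, and here we use the symplectic module.

The support $s(g)$ of $g\in\Gamma$ is the smallest codimension of an eigenspace of $g$ on $V\otimes\mathbf k$. The standard estimates for class sizes (see [LS1, 3.4]) give
$$1-z(g)=2s(g)/N+O\big((s(g)/N)^2\big),\qquad s(g)/N\le c\,(1-z(g)).\tag{a}$$

**5.2.** Let $0<\theta<1/10$, and let $g\in\Gamma$ have support $s$ with $1\le s\le\theta N$. Put $k=\lfloor\theta N/s\rfloor$. Let $h$ be the product of $k$ independent uniformly random conjugates of $g$. We show:

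(a) *We have $s(h)\le ks$, and $\mathbf E\,|\Gamma|^{(ks-s(h))/2N}\le|\Gamma|^{c\theta^2}$.*

Let $\lambda$ be the eigenvalue with $\operatorname{rk}(g-\lambda)=s$. It is the only eigenvalue of multiplicity $>N/2$. So $\lambda\in\mathbf F_Q$, and $\lambda^{-1}g$ is an isometry if $V$ carries a form. We divide each factor by $\lambda$. The support of a partial product $h'$ is then $t=\operatorname{rk}(h'-1)$.

Fix $h'$ and let $u$ be the next factor, so that $s+t\le\theta N$. Let $a$ be the dimension of the intersection of the images of $u-1$ and $h'^{-1}-1$. Let $b$ be the same number for their transposes. If $V$ carries a form, then $a=b$. Since $h'u-1=h'\big((u-1)-(h'^{-1}-1)\big)$, we have
$$0\le s+t-\operatorname{rk}(h'u-1)\le a+b.$$

Consider first the linear case, and write $u=\gamma\lambda^{-1}g\gamma^{-1}$ with $\gamma$ random. For given values $a,b$ to occur, $\gamma$ must send some $a$ independent vectors and $b$ independent covectors, chosen in fixed spaces of dimension $s$, into fixed spaces of dimension $t$. There are at most $q^{(a+b)(s+t)}$ choices for such a tuple and its image. Each tuple has an orbit of size at least $q^{(a+b)N-c(a+b)^2}$. So the probability is at most $q^{-(a+b)N+cs(s+t)}$.

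If $V$ carries a form, we use only the $a$ vectors. By Witt's theorem their orbit has size at least $Q^{aN-ca^2}$. So the probability is at most $Q^{-aN+cs(s+t)}$.

In all cases $|\Gamma|^{(a+b)/2N}\le q^{(a+b)N/2}$. Summing over $0\le a,b\le s$, we see that the conditional expectation of $|\Gamma|^{(a+b)/2N}$ is at most $q^{cs\theta N}$. Multiplying over the $k$ steps gives (a).

## 6. The main results

**Theorem 6.1.** *There is an absolute constant $c$ such that, for all $G$ and $q$, all irreducible characters $\chi$ of $\Gamma$ and all $g\in\Gamma$,*
$$|\chi(g)|\le(r+1)^{cr}\,q^{\frac12\dim\Lambda_\chi^g}.$$

By 2.3(a), $\chi$ is a linear combination of at most $c^r$ functions $\chi_A$ with $\mathbf c_A=\mathbf c_\chi$. By orthonormality, the coefficients have absolute value at most $1$. Now apply 2.2(a).

**Theorem 6.2.** *There is an absolute constant $c$ such that, if $p$ is good for $G$, then for all $\chi$ and $g$ as above,*
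$$|\chi(g)|\le(r+1)^{cr}\,\chi(1)^{\frac12(1+\dim Z(g)/\dim G)}.$$

This follows from Theorem 6.1, 3.3(c) and 2.4(a).

For $G$ classical and $g\in\Gamma$, we put
$$\tau(g)=\begin{cases}1-\sqrt{z(g)}&\text{if $p$ is good,}\\(1-z(g))/2&\text{if $p$ is bad.}\end{cases}$$
In both cases $(1-z)/2\le\tau\le1$ and $\tau=(1-z)/2+O((1-z)^2)$.

**Theorem 6.3.** *For every $\varepsilon>0$ there is $r_0$ with the following property. If $G$ has rank at least $r_0$, then for every $q$, every irreducible character $\chi$ of $\Gamma$ and every $g\in\Gamma$,*
$$|\chi(g)|\le\chi(1)^{1-(1-\varepsilon)\tau(g)}.$$

The proof occupies 6.4 and 6.5. Write $\chi(1)=|\Gamma|^x$, so that $0\le x\le1/2$. Put $\rho(g)=|\chi(g)|/\chi(1)$.

**6.4.** We have $|\Gamma|\le q^\Delta$ and $|Z_\Gamma(g)|\ge2^{-r}q^{\dim Z(g)}$. Hence $\dim Z(g)/\Delta\le z(g)+O(1/r)$. Moreover $M\,q^{O(r^{3/2})}=|\Gamma|^{o(1)}$ as $r\to\infty$, uniformly in $q$. We now combine Theorem 6.1 and 2.4(a) with 4.3(b) or 3.4(a); for $p=2$ we first replace type $C$ by type $B$. This gives:

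(a) *For any $\delta>0$, if $r$ is large, then $\rho(g)\le|\Gamma|^{\delta-x\tau(g)}$ for all $\chi$ and $g$.*

This says nothing when $x$ or $\tau(g)$ is small. We deal first with small $\tau(g)$, and show:

(b) *For any $\delta>0$, if $r$ is large, then $|\chi(g)|\le|\Gamma|^{\delta\tau(g)}\chi(1)^{1-\tau(g)}$ for all $\chi$ and $g$.*

Let $\theta>0$ be small, and take $r$ so large that (a) holds with $\theta^2$ in place of $\delta$. It suffices to prove
$$\rho(g)\le|\Gamma|^{\tau(g)(c\theta-x)}.\tag{c}$$
Let $s=s(g)$. If $s=0$, then $g$ is central and (c) is clear. If $s>\theta N$, then $\tau(g)\ge\theta/c$ by 5.1(a), and (c) follows from (a).

Otherwise let $k$ and $h$ be as in 5.2. By Schur's lemma, $(\chi(g)/\chi(1))^k=\mathbf E\,\chi(h)/\chi(1)$. By 5.1(a), $\tau(h)\ge s(h)/N-c\theta^2$. Using (a), the inequality $x\le1/2$ and 5.2(a), we get
$$\rho(g)^k\le|\Gamma|^{c\theta^2}\,\mathbf E\,|\Gamma|^{-xs(h)/N}\le|\Gamma|^{c\theta^2-xks/N}.$$
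As $ks/N\ge\theta/2$, it follows that $\rho(g)\le|\Gamma|^{(s/N)(c\theta-x)}$. Finally $\tau(g)=(s/N)(1+O(\theta))$ by 5.1(a). This gives (c), hence (b).

**6.5.** It remains to deal with small $x$. We may assume that $\chi\ne1$, so that $x>0$. We use two known results.

(a) For every $\varepsilon>0$ there is $\eta>0$ such that, for classical $\Gamma$ of large rank, $z(h)\le\eta$ implies $|\chi(h)|\le\chi(1)^\varepsilon$ for all irreducible $\chi$. See [GLT].

(b) $\Gamma$ has at most $cq^r$ conjugacy classes [FG]. Hence the proportion of elements $h$ with $z(h)>\eta$ is at most $cq^r|\Gamma|^{-\eta}$, which is at most $|\Gamma|^{-\eta/2}$ for large $r$.

Fix $\varepsilon$, take $\eta$ as in (a), and apply 6.4(b) with $\delta=\varepsilon\eta/8$. If $x\ge\eta/8$, then $|\Gamma|^\delta\le\chi(1)^\varepsilon$, and we are done.

Assume that $x<\eta/8$, and put $k=\lfloor\eta/4x\rfloor$. Then $|\Gamma|^{\eta/8}\le\chi(1)^k\le|\Gamma|^{\eta/4}$. Decompose $\chi^k=\sum m_\psi\psi$ into irreducible characters. By (a) and (b), for large $r$,
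$$\sum m_\psi\le\sum m_\psi^2=\frac1{|\Gamma|}\sum_{h\in\Gamma}|\chi(h)|^{2k}\le\chi(1)^{2k\varepsilon}+1\le\chi(1)^{3k\varepsilon}.$$
Put $\tau=\tau(g)$. We apply 6.4(b) to each $\psi$, and then Hölder's inequality:
$$\begin{aligned}|\chi(g)|^k&\le|\Gamma|^{\delta\tau}\sum m_\psi\psi(1)^{1-\tau}\\&\le|\Gamma|^{\delta\tau}\Big(\sum m_\psi\Big)^{\tau}\Big(\sum m_\psi\psi(1)\Big)^{1-\tau}\le\chi(1)^{k(1-\tau+4\varepsilon\tau)}.\end{aligned}$$
Taking $k$-th roots and replacing $\varepsilon$ by $\varepsilon/4$ proves Theorem 6.3.

**6.6.** The exponents cannot be improved. Let $\Gamma=SL_N(\mathbf F_q)$, and let $\chi$ be the nontrivial constituent of the permutation character on lines. Let $g$ be the sum of the identity matrix of size $d$ and an irreducible matrix of size $N-d$, where $2\le d\le N-2$. Then
$$\chi(g)=\frac{q^d-q}{q-1},\qquad\chi(1)=\frac{q^N-q}{q-1},\qquad z(g)=(d/N)^2+O(1/N).$$
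So $\chi(g)=\chi(1)^{\sqrt z+o(1)}$ as $N\to\infty$, and $z$ can tend to any point of $[0,1]$.

If instead $g$ is a transvection, then $\chi(g)$ has the order of magnitude of $\chi(1)^{1-1/(N-1)}$ as $q\to\infty$. The exponent in Theorem 6.2 is $1-1/(N+1)$. Thus the coefficient $1/2$ in the exponent $1-\frac12(1-\dim Z(g)/\dim G)$ cannot be replaced by a larger absolute constant.

**Corollary 6.7.** *Fix $\varepsilon>0$, and let $\Gamma$ run through classical groups with $r\to\infty$ and $q$ arbitrary. Let $h$ be the product of independent uniformly random conjugates of elements $g_1,\dots,g_k$ of $\Gamma$, where $k$ may vary.*

(a) *If $\sum\tau(g_i)\ge1+\varepsilon$, the total variation distance between the law of $h$ and the uniform law tends to $0$.*

(b) *If $\sum\tau(g_i)\ge2+\varepsilon$, every element of $\Gamma$ has probability $(1+o(1))/|\Gamma|$. In particular, for large $r$ the product of the $k$ conjugacy classes is $\Gamma$.*

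(c) *Suppose that all $g_i$ equal a noncentral element $g$ whose class has size $|\Gamma|^{o(1)}$. Then the distance in (a) tends to $0$ if $k\ge(1+\varepsilon)N/s(g)$, and tends to $1$ if $k\le(1-\varepsilon)N/s(g)$.*

Put $\rho_i(\chi)=|\chi(g_i)|/\chi(1)$. By the Plancherel formula, the square of the distance in (a) is at most $\sum_{\chi\ne1}\chi(1)^2\prod_i\rho_i(\chi)^2$. By Fourier inversion, the relative error in (b) is at most $\sum_{\chi\ne1}\chi(1)^2\prod_i\rho_i(\chi)$. By Theorem 6.3, under the respective hypotheses these sums are at most $\sum_{\chi\ne1}\chi(1)^{-\varepsilon/2}$ for large $r$. This tends to $0$ as $r\to\infty$, by [LS2, Theorem 1.2]. So (a) and (b) hold.

In (c) we have $\tau(g)=(1+o(1))s(g)/N$ by 5.1(a), so the first assertion follows from (a). If $k\le(1-\varepsilon)N/s(g)$, then $h$ has an eigenspace of dimension at least $\varepsilon N$. Hence $z(h)\ge\varepsilon^2/2$ for large $r$. By 6.5(b), the proportion of such elements in $\Gamma$ tends to $0$. This gives the second assertion.
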